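\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Q{{\bf Q}}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\A{{\bf A}}
\def\T{{\bf T}}
\def\Qbar{\overline{\Q}}
\def\SO{{\rm SO}}
\def\OO{{\rm O}}
\def\Sp{{\rm Sp}}
\def\GL{{\rm GL}}
\def\PGL{{\rm PGL}}
\def\PGU{{\rm PGU}}
\def\Frob{{\rm Frob}}
\def\Hom{{\rm Hom}}
\def\tr{{\rm tr}}
\def\gen{{\rm gen}}
\def\g{\mathfrak{g}}
\def\p{\mathfrak{p}}

\title[Tate classes on orthogonal Shimura varieties]{Tate classes on orthogonal Shimura varieties and the theta correspondence for $(\Sp_n,\SO_{n,2})$}
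\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G18, 14C25, 11F27, 11F80}
\keywords{Tate conjecture, special cycles, theta correspondence.}

\begin{document}

\begin{abstract}
We consider the Shimura variety of a rational quadratic space of signature $(n,2)$ and Witt index two, with $n\geq4$ even. We prove that, over every CM field, special cycles span the $\ell$-adic Tate classes in the generic part of its middle cohomology. This holds for a set of primes $\ell$ of positive density, and for all $\ell\geq5$ when $n=4$, which is the case of $\PGU_{2,2}$. It follows that special cycles span all the algebraic classes in that part and that, over solvable CM fields, their rank is the order of the pole of its $L$-function.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a globally generic cuspidal representation of $\PGU_{2,2}\simeq{\rm PGSO}_{4,2}$, the work of Furusawa and Morimoto (\cite{FM}, \cite{Mor}) shows that three properties are equivalent: having a non-zero Shalika period, having a pole at $s=1$ in the twisted exterior square $L$-function, and being a theta lift from ${\rm PGSp}_4$. Cauchi and Gutierrez Terradillos \cite{CG} worked out the local picture at inert primes, where every generic unramified representation is a theta lift and has a unique Shalika functional.

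A fourth property is expected to join this list. The $L$-function in question is the standard $L$-function of $\SO_{4,2}$, so it describes the middle cohomology of a Shimura fourfold. According to Tate's conjectures \cite{Tate}, its pole should be caused by algebraic surfaces on the fourfold, and these should account for all the Galois invariant classes. The same problem arises for $\SO_{n,2}$ and cycles of dimension $n/2$, for every even $n$.

For Hilbert modular surfaces, where $n=2$, it was solved over abelian fields by Harder, Langlands and Rapoport \cite{HLR}, and over all number fields in \cite{Kli} and \cite{MR}. Related results are known for Picard modular surfaces \cite{BR} and Hilbert modular fourfolds \cite{Ram1}. For general $n$, Bergeron, Millson and M\oe glin \cite{BMM}, joined by Li in \cite{BLMM}, proved that special cycles span the Hodge classes of codimension less than $(n+1)/3$. Only non-tempered representations contribute in that range. In this paper we treat the middle degree, which is where the tempered cohomology lies.

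\subsection{On the rank of special cycles}

Let $V$ be a quadratic space over $\Q$ of signature $(n,2)$, with $n=2r\geq4$. We assume that $V$ contains a totally isotropic plane, which is automatic if $n\geq6$. Let $X/\Q$ be the Shimura variety of $\SO(V)$ of any neat level. The lowest weight part of $H^n(X)$ decomposes according to Arthur parameters. A parameter is \emph{generic} if it is an isobaric sum $\psi=\boxplus_i\Pi_i$ of unitary cuspidal representations of general linear groups, which we call its \emph{blocks}. We write $H_\psi$ for the corresponding summand and $H_\gen$ for the sum of these summands. The latter is defined over $\Q$.

Positive definite subspaces of $V$ of dimension $r$ define special cycles of codimension $r$ on $X$. They can be twisted by a quadratic Dirichlet character $\eta$ (see \S\ref{ss:special}). Here and below, quadratic characters may be trivial.

\begin{theorem}[Theorem \ref{thm:lower}]\label{intro1}
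Let $\psi$ be a generic parameter having a quadratic character $\eta$ among its blocks. The components in $H_\psi$ of the $\eta$-twisted special cycles span a space of dimension at least $\frac12\dim H_\psi^{r,r}$.
\end{theorem}

The route from a pole to a theta lift, and from there to the theory of Kudla and Millson \cite{KM}, is that of \cite{BMM}. In the middle degree, however, the relevant discrete series has two-dimensional cohomology, and the Kudla--Millson form detects a single line in it. The remaining half of $H^{r,r}_\psi$ is usually not algebraic, so Hodge types no longer give a sharp upper bound for the rank of the cycles. We obtain one from the Galois action.

\subsection{The Tate conjecture over CM fields}

For a number field $k$, let $\mathcal{S}(k)\subseteq\mathcal{Z}(k)\subseteq H_\gen(r)$ be the $\Q$-vector spaces of generic components of the special cycles, resp.\ of all the cycles of codimension $r$, defined over $k$. Put
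\[\mathcal{T}_\ell(k)=\big(H_\gen\otimes\Q_\ell(r)\big)^{{\rm Gal}(\Qbar/k)}.\]

\begin{theorem}[Theorem \ref{thm:main}]\label{intro2}
There is a set $\mathcal{L}$ of primes of positive density, depending only on $X$, such that for every subfield $k$ of a CM number field and every $\ell\in\mathcal{L}$,
\[\mathcal{S}(k)\otimes\Q_\ell=\mathcal{T}_\ell(k).\]
In particular $\mathcal{S}(k)=\mathcal{Z}(k)$. If $n=4$, one can take for $\mathcal{L}$ the set of all primes $\ell\geq5$.
\end{theorem}

This includes all totally real fields and all abelian fields. The restriction on $k$ is needed only for those $\psi$ which have a dihedral form of weight one as a block. For every other generic $\psi$ the result holds over all number fields.

The multiplicities of the Galois representations of the blocks in $H_\psi$ are controlled by Zhu's stabilization of the Frobenius--Hecke traces \cite{Zhu}. The main difficulty is to show that a block of rank at least three hides no Tate classes. Its Galois representation is not known to be irreducible, and it may have a repeated Hodge--Tate weight. Eigenvalues of Frobenius do not settle the matter either, since every element of an odd special orthogonal group has the eigenvalue $1$. We use the fact that a hidden Tate class would absorb the repeated weight and leave only regular constituents. An argument of Patrikis and Taylor \cite{PT} can then be adapted to make these constituents potentially automorphic, which contradicts the cuspidality of the block.

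\subsection{The pole of the $L$-function}

The second of Tate's conjectures compares algebraic cycles with the partial $L$-function $L^S(s,H_\gen/k)$, and involves no choice of $\ell$.

\begin{theorem}[Theorem \ref{thm:pole}]\label{intro3}
If $k$ is a totally real or CM field which is Galois over $\Q$ with solvable group, then
\[\dim_\Q\mathcal{Z}(k)=-{\rm ord}_{s=r+1}L^S(s,H_\gen/k).\]
\end{theorem}

These results fall short of the full Tate conjecture for $X$ in three respects. We do not treat non-generic parameters. We do not construct cycles for the Tate classes of dihedral blocks, which are not defined over any CM field; for $n=2$ such cycles come from the Lefschetz $(1,1)$ theorem. Finally, we do not reach every prime $\ell$.

\subsection{Structure of the paper}
Section 2 fixes the notation and describes the generic cohomology. Section 3 proves Theorem \ref{intro1}. Section 4 decomposes the Galois representation on $H_\psi$ and states the precise form of Theorem \ref{intro2}, whose proof takes up Section 5. Section 6 contains the application to $L$-functions.

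\section{Notation}

Number fields are subfields of $\Qbar\subset\C$. We write $\Gamma_k={\rm Gal}(\Qbar/k)$, $c$ for complex conjugation and $\Frob_p$ for a geometric Frobenius. The letter $\iota$ denotes an isomorphism $\Qbar_\ell\simeq\C$, which we use to identify coefficients. A Galois representation is \emph{Artin} if its image is finite, and \emph{regular} if its Hodge--Tate weights are distinct. The letter $S$ denotes a sufficiently large finite set of primes.

\subsection{Groups}

Let $V$ and $n=2r$ be as in the introduction and let $G=\SO(V)$. When $n=4$, the space $V$ is similar to the sum of two hyperbolic planes and the norm form of an imaginary quadratic field, and the adjoint group of $G$ is $\PGU_{2,2}$.

Write $V_\R=V_+\oplus V_-$ as the orthogonal sum of a positive and a negative subspace. Put
\[K_\infty=\SO(n)\times\SO(2)\ \subset\ K_\infty^+={\rm S}(\OO(n)\times\OO(2))\ \subset\ \widetilde K_\infty=\OO(n)\times\OO(2).\]
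Let $\g=\mathfrak{k}\oplus\p$ be the complexified Cartan decomposition, with $\p=V_{+,\C}\otimes V_{-,\C}$. For a neat compact open subgroup $K\subset G(\A_f)$, the Shimura variety $X=X_K$ is smooth of dimension $n$ over $\Q$, and
\[X(\C)=G(\Q)\backslash G(\A)/K_\infty K.\]
We denote the spinor norm by ${\rm sp}:G(\A)\to\A^\times/\A^{\times2}$.

\subsection{Parameters}

We use Arthur's classification \cite{Art}, whose remaining ingredients are supplied by \cite{AGIKMS} and \cite{HD}, and its extension to all even orthogonal groups in \cite{CZ}. Every discrete automorphic representation $\pi$ of $G$ has a parameter $\psi=\boxplus_i\Pi_i[d_i]$ of total rank $n+2$, which gives its Satake parameters at almost all primes. The parameter is generic if every $d_i$ equals $1$. In that case the blocks $\Pi_i$ are distinct self-dual cuspidal representations of orthogonal type, and $\pi_\infty$ belongs to the $L$-packet of $\psi_\infty$. We write $c_p(\Pi_i)$ for the Satake parameter of $\Pi_i$ at $p$, and call the entries of its infinitesimal character its \emph{weights}.

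We shall use the following facts about unitary cuspidal representations $\Pi,\Pi'$ of general linear groups over a number field (\cite{JS}, \cite{Sha}). The function $L^S(s,\Pi\times\Pi'^\vee)$ has a simple pole at $s=1$ if $\Pi\simeq\Pi'$, and is finite and non-zero there otherwise. The cuspidal summands of an isobaric sum are determined by almost all of its Satake parameters. Over $\Q$, the eigenvalues $\alpha$ of $c_p(\Pi)$ satisfy $p^{-1/2}<|\alpha|<p^{1/2}$, and the exponents of $\Pi_\infty$ have real part in $(-\frac12,\frac12)$.

\subsection{Generic cohomology}\label{ss:coh}

Let $IH^*$ be the intersection cohomology of the Baily--Borel compactification of $X$. By Zucker's conjecture (proved by Looijenga and by Saper and Stern) and the theorem of Borel and Casselman,
\begin{equation}\label{eq:mats}
IH^*\otimes\C=\bigoplus_\pi m_{\rm disc}(\pi)\,H^*(\g,K_\infty;\pi_\infty)\otimes\pi_f^K.
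\end{equation}
Let $H_\psi$ be the sum of the terms with parameter $\psi$. From now on $\psi$ denotes a generic parameter with $H_\psi\neq0$.

\begin{lemma}\label{lem:shape}
Every $\pi$ contributing to $H_\psi$ is cuspidal, and $\pi_\infty$ is a discrete series. Taken together, the weights of the blocks are $0,0,\pm1,\dots,\pm r$. Moreover:
\begin{enumerate}
\item Either exactly two blocks have odd rank and each of them has the weight $0$ once, or all blocks have even rank and one of them has the weight $0$ twice.
\item A block whose weights are all zero is either a quadratic character, or the automorphic induction of a character of finite order of an imaginary quadratic field.
\end{enumerate}
\end{lemma}

\begin{proof}
The infinitesimal character of $\pi_\infty$ is that of the trivial representation, which gives the list of weights. As the weights are integers, the real parts of the exponents of $\psi_\infty$ lie in $\frac12{\bf Z}\cap(-\frac12,\frac12)$, so they vanish. Thus $\psi_\infty$ is the sum of two characters of order at most two and of the inductions of $(z/\bar z)^j$, for $1\leq j\leq r$. Its determinant is the discriminant character ${\rm sgn}^{r+1}$ of $V_\R$, hence the two characters are $1$ and ${\rm sgn}$. This is a discrete parameter, and $\pi$ is cuspidal by \cite{Wal}.

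Statement (1) holds because the weights of each block are symmetric about $0$. A block of rank two with weights $0,0$ has parameter $1\oplus{\rm sgn}$ at infinity, so its central character is an odd quadratic character. Being self-dual, the block is isomorphic to its twist by this character. It is therefore induced from a Hecke character of an imaginary quadratic field which is trivial at infinity. This proves (2).
\end{proof}

We call blocks of the second kind in (2) \emph{dihedral}.

Let $\T$ be the subalgebra of the rational spherical Hecke algebra away from $S$ consisting of the elements invariant under the outer automorphism at every prime. Its characters record the characteristic polynomials of the Satake parameters in $\OO(n+2,\C)$. It acts semisimply on $IH^*$. A parameter is generic if and only if, for almost all $p$, no two Satake eigenvalues have ratio $p$. This condition is invariant under ${\rm Aut}(\C)$, so an element of $\T$ cuts out a rational summand $H_\gen$ with $H_\gen\otimes\C=\bigoplus_\psi H_\psi$.

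By Lemma \ref{lem:shape}, $H_\gen$ is concentrated in degree $n$ and is represented by cuspidal harmonic forms. It therefore injects into $H^n(X)$ \cite{Bor}. If $\widetilde X$ is a smooth compactification of $X$ dominating the Baily--Borel one, the decomposition theorem shows that $IH^n$ and $H^n(\widetilde X)$ have the same image in $H^n(X)$. This has two consequences. The class of any cycle $Z$ of codimension $r$ lies in this image, so it has well defined components $[Z]_\psi\in H_\psi(r)$. Also, $H_\gen\otimes\Q_\ell$ is a subquotient of the cohomology of $\widetilde X$, so it is pure of weight $n$, de Rham, and crystalline for $\ell\notin S$.

Finally, a cuspidal harmonic form $\omega\in H_\psi$ is rapidly decreasing and defines a class with compact support \cite{Bor}. The elements of $\T$ are self-adjoint for the Poincar\'e pairing. Hence the pairing of $\omega$ with $[Z]$ depends only on $[Z]_\psi$.

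\section{On the rank of special cycles}

\subsection{Special cycles}\label{ss:special}

Let $U\subset V$ be a positive definite subspace of dimension $t\leq r$ and let $h\in G(\A_f)$. Right translation by $h$ gives a finite morphism to $X_K$ from the Shimura variety of $\SO(U^\perp)$ of level $\SO(U^\perp)(\A_f)\cap hKh^{-1}$. The direct image of its fundamental cycle is a cycle $Z(U,h)_K$ of codimension $t$, defined over $\Q$ \cite{Kud}. By a \emph{special cycle} we mean a rational linear combination of geometric irreducible components of the $Z(U,h)_K$ with $\dim U=r$.

Let $\eta$ be a quadratic character and let $K_\eta$ be the kernel of $\eta\circ{\rm sp}$ on $K$. Then $\eta\circ{\rm sp}$ defines a locally constant function $\varepsilon_\eta$ on $X_{K_\eta}(\C)$. By the reciprocity law for connected components \cite[\S1]{Kud}, $\Gamma_\Q$ acts on $\varepsilon_\eta$ through $\eta$. For $\dim U=r$, we let $Z_\eta(U,h)$ be the direct image of $\varepsilon_\eta\cdot Z(U,h)_{K_\eta}$ in $X_K$. It is a special cycle, and
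\begin{equation}\label{eq:eigen}
\sigma Z_\eta(U,h)=\eta(\sigma)Z_\eta(U,h)\qquad(\sigma\in\Gamma_\Q).
\end{equation}

\subsection{Global theta correspondence for $(\Sp_{2r},\SO(V))$}

Let $\theta(g,h;\Phi)$ be the theta kernel on $\Sp_{2r}(\A)\times\OO(V)(\A)$ attached to a Schwartz function $\Phi$ on $V(\A)^r$. For a cusp form $f$ on $G$, put
\[\theta(g;f,\Phi)=\int_{G(\Q)\backslash G(\A)}\theta(g,h;\Phi)f(h)\,dh.\]
We need the following case of \cite[Theorem 1.1]{GJS} (see also \cite{Moe}). If $\sigma$ is an irreducible cuspidal representation of $\OO(V)(\A)$ whose partial standard $L$-function has a pole at $s=\frac12\dim V-r=1$, then there is an automorphic character $\epsilon$, trivial on $G(\A)$, such that the theta lift of $\sigma\otimes\epsilon$ to $\Sp_{2r}$ is non-zero.

\begin{lemma}\label{lem:global}
Let $\psi'$ be a generic parameter with the trivial character as a block. If $f\neq0$ lies in the sum of the cuspidal representations of $G$ with parameter $\psi'$, then $\theta(\,\cdot\,;f,\Phi)\neq0$ for some $\Phi$.
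\end{lemma}

\begin{proof}
Let $\mathcal{N}_0$ be the space of smooth cusp forms with parameter $\psi'$ all of whose theta lifts vanish. It is stable under right translation and under conjugation by $\OO(V)(\Q)$. Let $\mathcal{N}$ be the space of cusp forms $F$ on $\OO(V)(\A)$ such that, for each $y\in\OO(V)(\A)$, the function $h\mapsto F(hy)$ on $G(\A)$ belongs to $\mathcal{N}_0$. This space is stable under right translation and under multiplication by the characters $\epsilon$. Integrating first over $G(\Q)\backslash G(\A)$, we see that all the theta lifts of its elements vanish.

Suppose that $f\in\mathcal{N}_0$. Choose a compact open subgroup $J=\prod J_p$ of $\OO(V)(\A_f)$ such that $J\cap G(\A_f)$ fixes $f$ and $J_q\subset G(\Q_q)$ for some prime $q$. Define
\[F(\gamma hj)=f(h)\qquad(\gamma\in\OO(V)(\Q),\ h\in G(\A),\ j\in J),\]
and let $F$ vanish elsewhere. This is well defined: the determinant at $q$ determines $\det\gamma$, hence $\det j$, hence the double coset $G(\Q)h(J\cap G(\A_f))$. For $y=\gamma h_0j$ we have $F(hy)=f(\gamma^{-1}h\gamma h_0)$, so $F$ is a non-zero element of $\mathcal{N}$.

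Consequently $\mathcal{N}$ contains an irreducible cuspidal representation $\sigma$. Its partial standard $L$-function is the product of $\zeta^S(s)$ and the $L$-functions of the other blocks of $\psi'$, so it has a pole at $s=1$. This contradicts the theorem just quoted.
\end{proof}

\subsection{The real place}

The group $\SO_0(n,2)$ has $n+2$ discrete series with the infinitesimal character of the trivial representation. Each has one-dimensional $(\g,K_\infty)$-cohomology, and exactly two contribute to the Hodge type $(r,r)$. Their lowest $K_\infty$-types have highest weights $(2,\dots,2,\pm2;0)$. They are interchanged by $K_\infty^+$, so their sum is an irreducible $(\g,K_\infty^+)$-module $\pi_0$. Let $E_0\subset\pi_0$ be its lowest $K^+_\infty$-type.

Let $M_\psi$ be the space of $(\g,K^+_\infty)$-homomorphisms from $\pi_0$ to the $K$-invariant cusp forms with parameter $\psi$. Then
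\begin{equation}\label{eq:half}
H_\psi^{r,r}=\Hom_{K_\infty}(\wedge^n\p,E_0)\otimes M_\psi,\qquad\dim H_\psi^{r,r}=2\dim M_\psi.
\end{equation}

The Fock model of the Weil representation at the real place is the polynomial algebra
\[\mathcal{P}={\rm Sym}(V_{+,\C}\otimes\C^r)\otimes{\rm Sym}(V_{-,\C}\otimes(\C^r)^\vee),\]
which we regard as a dense subspace of the Schwartz space of $V_\R^r$. The \emph{degree} of a $\widetilde K_\infty$-type is the smallest degree in which it occurs in $\mathcal{P}$. Denote by $[2^r]$ the irreducible representation of $\OO(n)$ with highest weight $(2,\dots,2)$. The type $[2^r]\boxtimes1$ has degree $2r$. By Cauchy's formula it occurs exactly once in that degree, because the representation of $\GL_r$ with highest weight $(2,\dots,2)$ is a character. Let $\mathcal{H}_0\subset\mathcal{P}$ be this copy. As a $K_\infty^+$-module it is irreducible and dual to $E_0$.

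\begin{lemma}\label{lem:arch}
If $B:\mathcal{P}\times\pi_0\to\C$ is a non-zero $(\g,K_\infty^+)$-invariant bilinear form, then $B$ is non-zero on $\mathcal{U}(\mathfrak{sp}_{2r})\mathcal{H}_0\times E_0$.
\end{lemma}

\begin{proof}
We use two results of Howe \cite[\S\S3--4]{How}. Suppose that an irreducible $(\g,\widetilde K_\infty)$-module is a quotient of $\mathcal{P}$, and let $\tau$ be one of its $\widetilde K_\infty$-types of minimal degree $d$. First, $\tau$ occurs in the joint harmonics. Second, the $\tau$-isotypic part of the maximal isotypic quotient of $\mathcal{P}$ is generated under $\mathfrak{sp}_{2r}$ by the image of the polynomials of type $\tau$ and degree $d$.

The module $\pi_0$ has two extensions $\pi^+$ and $\pi^-$ to $(\g,\widetilde K_\infty)$, in which $E_0$ becomes $[2^r]\boxtimes1$ and $[2^r]\boxtimes\det$. These types have degrees $2r$ and $2r+2$. We claim that they have minimal degree. By \cite[Theorem 2.5]{VZ}, every $K_\infty$-type of $\pi_0$ has highest weight
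\[(2+a_1,\dots,2+a_{r-1},\pm(2+a_r);y),\qquad a_i\geq0,\quad \textstyle\sum a_i\geq|y|,\quad\sum a_i\equiv y\pmod2.\]
A $\widetilde K_\infty$-type containing it has degree at least $2r+\sum a_i+|y|$. This is at least $2r+2$ unless the type is the lowest one, which proves the claim. All types of $\widetilde K_\infty$ are self-dual, so the claim also holds for the contragredients.

Write $B=B^++B^-$, where $B^\pm$ is $(\g,\widetilde K_\infty)$-invariant on $\mathcal{P}\times\pi^\pm$. In the joint harmonics for $\Sp_{2r}$, a type of $\OO(n)$ whose highest weight has $r$ non-zero entries occurs only with the trivial type of $\OO(2)$ \cite[Proposition 4]{Paul}. The first result of Howe gives $B^-=0$. The second, applied to $B=B^+$, gives the lemma.
\end{proof}

Choose orthonormal bases of $V_\pm$. Let $z_{\alpha j}$ be the resulting variables in the first factor of $\mathcal{P}$, and $\xi_{\alpha\mu}$ the resulting basis of $\p^\vee$. Up to a non-zero constant, the Kudla--Millson form \cite{KM} is
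\[\varphi_{\rm KM}=\bigwedge_{j=1}^r\bigwedge_{\mu=1}^2\Big(\sum_{\alpha=1}^nz_{\alpha j}\,\xi_{\alpha\mu}\Big)\in\Hom_{K_\infty}(\wedge^n\p,\mathcal{P}).\]
Its values have degree $2r$. Let $\varphi_0$ be its projection to $\Hom_{K_\infty}(\wedge^n\p,\mathcal{H}_0)$. Let $b$ be a non-zero $K_\infty^+$-invariant pairing on $\mathcal{H}_0\times E_0$, let $(e_I)$ be an orthonormal basis of $\wedge^n\p$, and let $*$ be the Hodge star.

\begin{lemma}\label{lem:alpha}
There is $\alpha_0\in\Hom_{K_\infty}(\wedge^n\p,E_0)$ such that $\sum_Ib(\varphi_0(e_I),\alpha_0(*e_I))\neq0$.
\end{lemma}

\begin{proof}
The sum defines a perfect pairing between $\Hom_{K_\infty}(\wedge^n\p,\mathcal{H}_0)$ and $\Hom_{K_\infty}(\wedge^n\p,E_0)$, so it is enough to see that $\varphi_0\neq0$. Let $w_1,\dots,w_r$ be a basis of a maximal isotropic subspace of $V_{+,\C}$ and let $u_1,u_2$ be the basis of $V_-$. The value of $\varphi_{\rm KM}$ on $\bigwedge_i(w_i\otimes u_1)\wedge(w_i\otimes u_2)$ is $\pm\det\big(\sum_\alpha w_{i\alpha}z_{\alpha j}\big)_{i,j}^2$. This is a non-zero highest weight vector in $\mathcal{H}_0$.
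\end{proof}

\subsection{The lower bound}

We recall the theorem of Kudla and Millson (\cite[Theorem 2]{KM}; see \cite{Kud} for the adelic form). Let $\Omega$ be the invariant K\"ahler form, let $\omega$ be a closed rapidly decreasing $n$-form on $X_K(\C)$, and let $\Phi_f$ be a $K$-invariant Schwartz function on $V(\A_f)^r$. Then
\begin{equation}\label{eq:KM}
g\longmapsto\int_{X_K(\C)}\theta(g,\,\cdot\,;\varphi_{\rm KM}\otimes\Phi_f)\wedge\omega\qquad(g\in\Sp_{2r}(\R))
\end{equation}
comes from a holomorphic Siegel modular form. Its Fourier coefficient at a positive semi-definite matrix of rank $t$ is a linear combination of the integrals of $\omega\wedge\Omega^{r-t}$ over cycles $Z(U,h)_K$ with $\dim U=t$.

\begin{theorem}\label{thm:lower}
If the quadratic character $\eta$ is a block of $\psi$, the classes $[Z_\eta(U,h)]_\psi$ span a space of dimension at least $\frac12\dim H_\psi^{r,r}$.
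\end{theorem}

\begin{proof}
Fix an isomorphism $\pi_0\simeq\pi_0\otimes(\eta_\infty\circ{\rm sp})$. Multiplication by $\eta\circ{\rm sp}$ turns $x\in M_\psi$ into a homomorphism $x'$ from $\pi_0$ to the $K_\eta$-invariant cusp forms with parameter $\psi\otimes\eta$. Let $\omega_x'=x'\circ\alpha_0$, a cuspidal harmonic form on $X_{K_\eta}(\C)$. The form $\omega_x=\varepsilon_\eta\omega'_x$ descends to $X_K(\C)$, lies in $H_\psi^{r,r}$, and is linear in $x$.

By \eqref{eq:half} and the last paragraph of \S\ref{ss:coh}, it suffices to show that the linear forms $x\mapsto\int_{Z_\eta(U,h)}\omega_x$ have no common zero other than $x=0$.

Let $x\neq0$. The trivial character is a block of $\psi\otimes\eta$. By Lemma \ref{lem:global} and the density of $\mathcal{P}$, there is a function $\Phi_f$ for which the invariant form
\[B_g(\varphi,u)=\theta(g;x'(u),\varphi\otimes\Phi_f)\qquad(\varphi\in\mathcal{P},\ u\in\pi_0)\]
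is non-zero at $g=1$. After averaging, we may assume that $\Phi_f$ is $K_\eta$-invariant. If $B_g$ vanished on $\mathcal{H}_0\times E_0$ for all $g\in\Sp_{2r}(\R)$, differentiation in $g$ would contradict Lemma \ref{lem:arch}. So for some $g$ the restriction of $B_g$ to $\mathcal{H}_0\times E_0$ equals $\beta b$, with $\beta\neq0$.

At this $g$, the integral \eqref{eq:KM} for $\omega_x'$ and the level $K_\eta$ is a non-zero multiple of
\[\sum_IB_g(\varphi_{\rm KM}(e_I),\alpha_0(*e_I))=\beta\sum_Ib(\varphi_0(e_I),\alpha_0(*e_I)).\]
The equality holds because $E_0$ pairs trivially with the other $K_\infty^+$-types in degree $2r$. The right hand side is non-zero by Lemma \ref{lem:alpha}. Now $\omega_x'\wedge\Omega=0$, since this is a harmonic form of degree $n+2$ attached to a discrete series. Only the Fourier coefficients of rank $r$ can therefore be non-zero, and for some $U$ and $h$ we get
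\[\int_{Z_\eta(U,h)}\omega_x=\int_{Z(U,h)_{K_\eta}}\omega_x'\neq0.\qedhere\]
\end{proof}

\section{Tate classes in the generic cohomology}

\subsection{The Galois representations of the blocks}

For each block $\Pi_i$ and each $\iota$, there is a continuous semisimple representation $\rho_i=\rho_{i,\iota}$ of $\Gamma_\Q$ over $\Qbar_\ell$ with the following properties:
\begin{itemize}
\item it is unramified at $p\notin S\cup\{\ell\}$, and $\rho_i(\Frob_p)$ has the same characteristic polynomial as $c_p(\Pi_i)$;
\item its Hodge--Tate--Sen weights are the weights of $\Pi_i$;
\item it preserves a non-degenerate symmetric bilinear form.
\end{itemize}
If the weights are distinct, this is \cite[Theorem 2.1.1]{BLGGT}, the sign being due to \cite{BC}. If the weight $0$ is repeated, $\Pi_i$ is a twist of a weakly regular odd algebraic representation. The existence and the weights are then given by \cite[Theorem 9.10]{FP} and \cite[Theorem 6.11.2]{BP}, and the sign follows from \cite{BW} after a suitable imaginary quadratic base change. For a dihedral block, $\rho_i$ is an irreducible Artin representation and $\rho_i(c)$ has eigenvalues $1$ and $-1$.

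\begin{proposition}\label{prop:LK}
There are integers $m_i\geq0$, independent of $\iota$, such that
\[H_\psi(r)^{\rm ss}\simeq\bigoplus_i\rho_i^{\oplus m_i}.\]
If $\Pi_i$ has odd rank, then $m_i=\frac12\dim H_\psi^{r,r}$.
\end{proposition}

\begin{proof}
When $G$ is quasi-split at every prime, a more precise trace identity than \eqref{eq:trace} below is proved in \cite[Chapter 9]{Zhu}. The identity we need does not require that hypothesis.

An elliptic endoscopic group of $G$ is a product $H=H^+\times H^-$ of quasi-split special orthogonal groups in even dimensions $d^+$ and $d^-$, with $d^++d^-=n+2$. By \cite[Theorem 1]{Zhu}, for $f$ in the Hecke algebra of level $K$, almost all $p$ and all large $a$,
\begin{equation}\label{eq:zhu}
\sum_j(-1)^j\tr(f^p\times\Frob_p^a\mid IH^j)=\sum_Hi(G,H)\,ST^H(f_\infty^Hf_p^Hf^{H,p}).
\end{equation}
Here $i(G,H)$ is a constant, $f^{H,p}$ is the prime-to-$p$ part of a transfer of $f$, and $f^H_\infty$ is a fixed stable cuspidal function. The function $f_p^H$ is Kottwitz's spherical function \cite[\S7]{Kot}, whose Satake transform at a parameter $(c^+,c^-)$ is
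\[p^{ar}\big(\tr\,(c^+)^a-\tr\,(c^-)^a\big).\]
Since $f_\infty^H$ is stable cuspidal, $ST^H$ can be replaced by the discrete part $S^H_{\rm disc}$ of the stable trace formula (\cite{Peng}; see \cite[Chapter 9]{Zhu}).

Take $f={\bf 1}_K*t$ with $t\in\T\otimes\C$. Only finitely many $H$ occur. By the fundamental lemma, the transfer of $f$ is the product of a fixed function at $S$ and the image of $t$ in the spherical Hecke algebra of $H$ away from $S$. With the components at $S$ and $\infty$ fixed, $S^H_{\rm disc}$ is a finite linear combination of characters of that Hecke algebra. By \cite[\S\S3.3--3.4]{Art}, each of these characters is given at almost all primes by a pair $(\psi^+,\psi^-)$ of isobaric automorphic representations of ranks $d^+$ and $d^-$.

Finitely many characters of $\T$ thus appear on the two sides of \eqref{eq:zhu}. Choose $t$ with value $1$ on those nearly equivalent to $\psi$ and $0$ on the others. The left hand side becomes the trace of $\Frob_p^a$ on $H_\psi$. On the right hand side, only the pairs with $\psi^+\boxplus\psi^-=\psi$ remain, and then $\psi^\pm$ are complementary sums of blocks. As $d^\pm$ are even, the two blocks of odd rank, if there are any, always lie on the same side. We obtain complex numbers $m_i$, equal for the two blocks of odd rank, with
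\begin{equation}\label{eq:trace}
\tr(\Frob_p^a\mid H_\psi(r))=\sum_im_i\,\tr\,c_p(\Pi_i)^a
\end{equation}
for almost all $p$ and all large $a$. Both sides are linear combinations of exponential functions of $a$, so \eqref{eq:trace} holds for $a=1$ as well. By Chebotarev's theorem, $[H_\psi(r)]=\sum m_i[\rho_i]$ in the complexified Grothendieck group.

The multiplicity of the Hodge--Tate weight $j$ in $H_\psi(r)$ is $\dim H_\psi^{r+j,r-j}$. Here we use the de Rham comparison theorem and the fact that the Hodge structure on cuspidal cohomology is given by the types of harmonic forms \cite{HZ}. If $\Pi_i$ has a weight $j\neq0$, no other block has it, and so $m_i=\dim H_\psi^{r+j,r-j}$. If $\Pi_i$ has odd rank, Lemma \ref{lem:shape}(1) gives $2m_i=\dim H^{r,r}_\psi$, and the same holds for a dihedral block. By \eqref{eq:half}, every $m_i$ is a non-negative integer independent of $\iota$.
\end{proof}

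\subsection{Statement of the main theorem}

\begin{definition}
A number field $k$ is \emph{admissible for $\psi$} if $\rho_i^{\Gamma_k}=0$ for every dihedral block $\Pi_i$ of $\psi$. It is \emph{admissible} if this holds for all generic $\psi$ with $H_\psi\neq0$.
\end{definition}

If $\psi$ has no dihedral block, every number field is admissible for $\psi$.

\begin{lemma}\label{lem:CM}
Every subfield of a CM number field is admissible.
\end{lemma}

\begin{proof}
Such a field $k$ lies in a CM field $k'$ which is Galois over $\Q$, and $c$ is central in ${\rm Gal}(k'/\Q)$. An irreducible representation of $\Gamma_\Q$ with a non-zero $\Gamma_k$-fixed vector factors through ${\rm Gal}(k'/\Q)$, so $c$ acts on it by a scalar. This is not the case for a dihedral block.
\end{proof}

Let $e_\psi(k)\in\{0,1,2\}$ be the number of blocks of $\psi$ which are quadratic characters trivial on $\Gamma_k$, and put
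\[d_\psi(k)=\tfrac12\,e_\psi(k)\dim H_\psi^{r,r}.\]

\begin{theorem}\label{thm:main}
There is a set $\mathcal{L}$ of primes of positive Dirichlet density, depending only on $V$ and $K$, with the following property. Let $\ell\in\mathcal{L}$ and let $k$ be admissible for $\psi$. Then, for every $\iota$, the space $H_\psi(r)^{\Gamma_k}$ has dimension $d_\psi(k)$ and is spanned by components of special cycles defined over $k$. Consequently, for every admissible $k$,
\[\mathcal{S}(k)=\mathcal{Z}(k),\qquad\mathcal{S}(k)\otimes\Q_\ell=\mathcal{T}_\ell(k),\qquad\dim_\Q\mathcal{Z}(k)=\sum_\psi d_\psi(k).\]
If $n=4$, the set of all primes $\ell\geq5$ has this property.
\end{theorem}

\section{Proof of Theorem \ref{thm:main}}

\subsection{First reduction: Artin constituents}

Call a block $\Pi_i$ \emph{large} if its rank is at least three and $m_i>0$. There are finitely many large blocks at level $K$.

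\begin{proposition}\label{prop:first}
The conclusions of Theorem \ref{thm:main} hold for a prime $\ell$ if, for every $\iota$ and every large block $\Pi_i$, the representation $\rho_{i,\iota}$ has no Artin constituent.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:LK},
\[\dim H_\psi(r)^{\Gamma_k}\leq\sum_im_i\dim\rho_i^{\Gamma_k}.\]
An irreducible representation with a non-zero $\Gamma_k$-fixed vector is Artin. So the large blocks do not contribute to the sum. A block of rank two either has no weight $0$ or is dihedral, and in both cases it does not contribute. The blocks of rank one contribute $d_\psi(k)$.

Conversely, let $\eta$ be a block trivial on $\Gamma_k$. By \eqref{eq:eigen}, the cycles $Z_\eta(U,h)$ are defined over $k$. By Theorem \ref{thm:lower}, their components span a space of dimension at least $\frac12\dim H_\psi^{r,r}$. The group $\Gamma_\Q$ acts on this space through $\eta$, so the spaces given by distinct blocks are independent. Their sum has dimension at least $d_\psi(k)$ and must be all of $H_\psi(r)^{\Gamma_k}$. The remaining assertions follow by summing over $\psi$ and using the inclusions $\mathcal{S}(k)\otimes\Q_\ell\subseteq\mathcal{Z}(k)\otimes\Q_\ell\subseteq\mathcal{T}_\ell(k)$.
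\end{proof}

\begin{remark}
In particular, Theorem \ref{thm:main} holds at any prime $\ell$ where the representations of the large blocks are irreducible.
\end{remark}

\subsection{Second reduction: the choice of the primes}

Let $\Pi$ be a large block of rank $N$, with Galois representations $\rho_\iota$, and let $P_p$ be the characteristic polynomial of $c_p(\Pi)$. Since $\rho_\iota$ is a summand of $H_\psi(r)^{\rm ss}$, it is de Rham, it is crystalline for $\ell\notin S$, and all the conjugates of the roots of $P_p$ have absolute value $1$.

The coefficients of the $P_p$, for $p\notin S$, generate a number field $E$. For blocks with distinct weights this is Clozel's rationality theorem. At most one block of $\psi$ has a repeated weight, and for that block the claim follows by division, because the coefficients of the product of the polynomials of all the blocks are eigenvalues of $\T$ on $H_\gen$. Thus the $\rho_\iota$ form a compatible system over $E$. The roots of $P_p$ are stable under inversion and have absolute value $1$ in every embedding. It follows that $E$ is totally real and that the roots lie in a CM field.

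\begin{lemma}\label{lem:p}
There is a prime $p\notin S$ such that every root of $P_p$ other than $1$ is simple, and $1$ has multiplicity at most two.
\end{lemma}

\begin{proof}
Fix $\iota$, let $\mathcal{G}_\iota$ be the Zariski closure of the image of $\rho_\iota$, and let $T$ be a maximal torus of $\mathcal{G}_\iota^\circ$. By Sen's theorem, a conjugate of the Hodge--Tate cocharacter factors through $T$. The characters of $T$ on $\rho_\iota$ which pair non-trivially with this cocharacter are therefore simple. There are at most two others, and they are permuted by inversion. Hence only the trivial character can be repeated, and it occurs at most twice. The required property then holds on a dense open subset of $\mathcal{G}_\iota^\circ$, which contains a Frobenius element by Chebotarev's theorem.
\end{proof}

Choose such a prime $p$ for each large block. Let $M$ be a CM field, Galois over $\Q$, which contains the fields $E$ and the roots of these finitely many polynomials $P_p$. Let $\mathcal{L}_0$ be the set of primes $\ell\notin S$, different from the chosen primes, which are unramified in $M$ and have Frobenius $c\in{\rm Gal}(M/\Q)$. It has positive density. The next lemma adapts the method of \cite[\S1]{PT} to a system which need not be regular.

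\begin{lemma}\label{lem:selfdual}
Let $\ell\in\mathcal{L}_0$ and let $\tau$ be an irreducible constituent of $\rho_\iota$ with a non-zero Hodge--Tate weight. Then $\tau$ preserves a non-degenerate symmetric bilinear form.
\end{lemma}

\begin{proof}
Let $\sigma\in{\rm Gal}(\Qbar_\ell/\Q_\ell)$ be a lift of Frobenius, acting on coefficients. It induces $c$ on $\iota^{-1}(M)$, so it fixes $\iota^{-1}(E)$ pointwise and ${}^\sigma\rho_\iota\simeq\rho_\iota$. The constituent ${}^\sigma\tau$ has the same Hodge--Tate weights as $\tau$. The non-zero weights of $\rho_\iota$ are simple, hence ${}^\sigma\tau\simeq\tau$. It follows that the eigenvalues of $\tau(\Frob_p)$ are stable under $\alpha\mapsto c(\alpha)=\alpha^{-1}$.

Thus $\tau^\vee$ is a constituent of $\rho_\iota$ on which $\Frob_p$ has the same eigenvalues as on $\tau$. If $\tau^\vee\not\simeq\tau$, Lemma \ref{lem:p} forces $\dim\tau=1$. But a de Rham character of $\Gamma_\Q$ which is pure of weight zero has finite order, contrary to our assumption on the weights. So $\tau$ is self-dual. It occurs once in $\rho_\iota$, and therefore the symmetric form on $\rho_\iota$ is non-degenerate on it.
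\end{proof}

\begin{lemma}\label{lem:residual}
For $\ell$ in a set of density one, every irreducible constituent $\tau$ of $\rho_\iota$ has reduction $\bar\tau$ which is irreducible on $\Gamma_{\Q(\zeta_\ell)}$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.2]{PSW}, the irreducible constituents of a semisimple compatible system, crystalline with bounded weights at almost all primes, have irreducible reduction for $\ell$ in a set of density one. No regularity is required. To have representations defined over the completions of $E$, we apply this to $\rho_\iota^{\oplus N!}$.

Let $\ell$ be large and in that set, and suppose that $\bar\tau$ becomes reducible on $\Gamma_{\Q(\zeta_\ell)}$. By Clifford theory, $\bar\tau\simeq\bar\tau\otimes\chi$ for a non-trivial character $\chi$ of ${\rm Gal}(\Q(\zeta_\ell)/\Q)$. Taking determinants gives $\chi^{\dim\tau}=1$. Let $\omega$ be a fundamental character of level $h=N!$. By Fontaine--Laffaille theory, the characters of inertia at $\ell$ occurring in $\bar\tau$ have the form $\omega^{\sum_{j<h}a_j\ell^j}$ with $|a_j|\leq r$. So $\chi$ restricts to inertia as $\omega^b$, with $|b|\leq2r(\ell^h-1)/(\ell-1)$. For $\ell>2rN+1$, the congruence $b\dim\tau\equiv0\pmod{\ell^h-1}$ implies $b=0$. Then $\chi$ is unramified at $\ell$, hence trivial, which is a contradiction.
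\end{proof}

Let $\mathcal{L}$ be the set of $\ell\in\mathcal{L}_0$ with $\ell\geq2(n+3)$ for which Lemma \ref{lem:residual} holds for every large block and every $\iota$. It has the same density as $\mathcal{L}_0$.

\subsection{Third reduction: potential automorphy}

We use the following form of \cite[Theorem 4.5.1]{BLGGT} (see Corollary 4.5.2 and \S5.4 there for totally real fields). Suppose we are given finitely many orthogonal $\ell$-adic representations $\tau$ of $\Gamma_\Q$, unramified almost everywhere, with $\ell\geq2(\dim\tau+1)$. Suppose that each is crystalline with distinct Hodge--Tate weights in an interval of length at most $\ell-2$, and is residually irreducible on $\Gamma_{\Q(\zeta_\ell)}$. Then there is a totally real Galois field $F$ over which all of them remain irreducible and are attached to cuspidal representations. By solvable descent, the same holds over each $F'\subseteq F$ with ${\rm Gal}(F/F')$ solvable.

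\begin{proposition}\label{prop:irr}
Let $\ell\in\mathcal{L}$. If each irreducible constituent of $\rho_\iota$ is Artin or regular, then $\rho_\iota$ is irreducible. In any case, $\rho_\iota$ has no Artin constituent.
\end{proposition}

\begin{proof}
The sum of the Artin constituents is the space of vectors fixed by $\mathcal{G}_\iota^\circ$. It is non-degenerate for the symmetric form and has dimension at most two. So each Artin constituent is a character or is induced from a character of a quadratic field. The irreducible summands of its restriction to any number field are attached to cuspidal representations.

A regular constituent which is not Artin has a non-zero weight, since a de Rham character of $\Gamma_\Q$ with Hodge--Tate weight zero has finite order. By Lemmas \ref{lem:selfdual} and \ref{lem:residual}, the theorem above applies to these constituents and gives a field $F$. By Brauer's theorem we can write
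\[1=\sum_tn_t\,{\rm Ind}_{\Gamma_{F_t}}^{\Gamma_\Q}\chi_t,\]
where $n_t\in{\bf Z}$, the groups ${\rm Gal}(F/F_t)$ are solvable, and $\chi_t$ is a character of ${\rm Gal}(F/F_t)$. Under the hypothesis of the first assertion, every irreducible summand of $\rho_\iota|_{\Gamma_{F_t}}$ is attached to a cuspidal representation, which is unitary by purity. Hence $L^S(s,(\rho_\iota\otimes\rho_\iota^\vee)|_{\Gamma_{F_t}}\otimes\chi_t)$ has a pole at $s=1$ of order exactly $\dim\Hom_{\Gamma_{F_t}}(\rho_\iota,\rho_\iota\otimes\chi_t)$. By Frobenius reciprocity,
\[1=-{\rm ord}_{s=1}L^S(s,\Pi\times\Pi^\vee)=\sum_tn_t\dim\Hom_{\Gamma_{F_t}}(\rho_\iota,\rho_\iota\otimes\chi_t)=\dim{\rm End}_{\Gamma_\Q}(\rho_\iota).\]
So $\rho_\iota$ is irreducible.

Suppose now that $\rho_\iota$ has an Artin constituent. It uses at least one copy of the weight $0$, which is the only weight that can be repeated and occurs at most twice. All the other constituents are therefore regular. By the first assertion $\rho_\iota$ is irreducible, hence Artin. This is impossible, since $N\geq3$ and so $\Pi$ has a non-zero weight.
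\end{proof}

Propositions \ref{prop:first} and \ref{prop:irr} prove Theorem \ref{thm:main}, apart from its last sentence.

\subsection{The case of $\PGU_{2,2}$}

When $n=4$, every block has rank at most six, and the following proposition completes the proof. The use of two-dimensional modularity in rank five goes back to Ramakrishnan's work on $\GL_4$ \cite{Ram2}.

\begin{proposition}
If $\Pi$ is a large block of rank $N\leq6$ and $\ell\geq5$, then $\rho_\iota$ has no Artin constituent.
\end{proposition}

\begin{proof}
In a semisimple compatible system, the following are independent of $\iota$: the group of components of $\mathcal{G}_\iota$, the formal character of $\mathcal{G}_\iota^\circ$ (\cite{Ser}; see \cite[Lemma 5.3.1]{BLGGT}), and its semisimple rank \cite[Theorem 3.19, Remark 3.22]{Hui}.

Suppose that $\mathcal{G}_\iota^\circ$ fixes a non-zero vector. Then the trivial character of a maximal torus occurs in the formal character. By the proof of Lemma \ref{lem:p}, it occurs once if $N$ is odd and twice if $N$ is even, and all the other characters are simple.

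Choose $\iota_0$ above a prime of $\mathcal{L}$. By Proposition \ref{prop:irr}, the group $\mathcal{G}_{\iota_0}^\circ$ has no fixed vector. There are three non-trivial irreducible representations of connected reductive groups which have dimension at most six and a zero weight: that of $\SO_3$ in dimension three, and those of $\PGL_2$ and $\SO_5$ in dimension five. In each of them the zero weight is simple. This excludes $N=4$. If $N=3$, then $\mathcal{G}_{\iota_0}^\circ=\SO_3$ while $\mathcal{G}_\iota^\circ\subseteq\SO_2$, and the semisimple ranks differ.

Let $N=6$. Then $\mathcal{G}_{\iota_0}^\circ=\SO_3\times\SO_3$, acting on the sum of two non-isomorphic summands of dimension three. If these were stable under $\Gamma_\Q$ they would be regular constituents, which Proposition \ref{prop:irr} forbids. So $\Gamma_\Q$ interchanges them, and $\rho_{\iota_0}\simeq\rho_{\iota_0}\otimes\chi$ for a non-trivial quadratic character $\chi$. Comparing traces gives $\rho_\iota\simeq\rho_\iota\otimes\chi$.

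The group $\mathcal{G}^\circ_\iota$ is semisimple, and its non-zero weights are $\pm x,\pm y$, with $x$ and $y$ independent. Let $\tau$ be the orthogonal complement of its fixed space, of dimension four or five. If $\tau$ were reducible under $\mathcal{G}_\iota^\circ$, it would contain the standard representation of a factor ${\rm SL}_2$ with multiplicity one, which cannot happen in an orthogonal representation. Thus $\tau$ is irreducible on every open subgroup of $\Gamma_\Q$. By Schur's lemma, this contradicts $\tau\simeq\tau\otimes\chi$.

Let $N=5$. The representation $\rho_{\iota_0}$ is regular, hence irreducible by Proposition \ref{prop:irr}. By Clifford theory and the list above, $\mathcal{G}_{\iota_0}^\circ$ is $\PGL_2$ or $\SO_5$. Twist $\Pi$ by its central character, so that the determinant becomes trivial. Both groups are their own normalizers in $\SO_5$, so $\mathcal{G}_{\iota_0}$ is connected. Therefore $\mathcal{G}_\iota$ is a connected semisimple subgroup of $\SO_4$ with simple non-zero weights in dimension four, and so $\mathcal{G}_\iota=\SO_4$.

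Project $\rho_\iota$ to one of the two factors $\PGL_2$ of the adjoint group. By Tate's theorem, the projection lifts to a representation $\tau_1$ of dimension two which is unramified almost everywhere. Locally at $\ell$ there is a de Rham lift \cite[\S3.2]{Pat}. It differs from $\tau_1$ by a character, whose restriction to inertia extends to a character of $\Gamma_\Q$ unramified outside $\ell$. We may thus take $\tau_1$ de Rham. Then
\[\rho_\iota\simeq1\oplus(\tau_1\otimes\tau_2),\qquad\det\tau_1\det\tau_2=1,\]
where $\tau_2$ is de Rham because it is a summand of $\tau_1^\vee\otimes\rho_\iota$. Both $\tau_j$ are irreducible and regular, and they have the same parity. If they were even, $\tr\,\rho_\iota(c)$ would be $5$ or $-3$, whereas it is $\pm1$ by \cite{CLH}. So they are odd.

For $\ell\geq5$, every odd irreducible regular geometric representation of $\Gamma_\Q$ of dimension two is modular up to twist \cite[Theorem 1.0.4]{Pan}. Hence $L^S(s,\Pi)=\zeta^S(s)L^S(s,\pi_1\times\pi_2)$ for unitary cuspidal representations $\pi_1,\pi_2$ of $\GL_2$. The right hand side has a pole at $s=1$, which contradicts the cuspidality of $\Pi$.
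\end{proof}

\section{An application to $L$-functions}

For a number field $k$ and a set $S$ containing $\ell$, define
\[L^S(s,H_\gen/k)=\prod_{v\nmid S}\det\big(1-q_v^{-s}\Frob_v\mid H_\gen\otimes\Q_\ell\big)^{-1},\]
where $q_v$ is the cardinality of the residue field at $v$. By Proposition \ref{prop:LK}, the factors do not depend on $\ell$.

\begin{theorem}\label{thm:pole}
Let $k$ be an admissible number field which is Galois over $\Q$ with solvable group. Then $L^S(s,H_\gen/k)$ extends meromorphically to $\C$, and
\[-{\rm ord}_{s=r+1}L^S(s,H_\gen/k)=\dim_\Q\mathcal{Z}(k)=\dim_\Q\mathcal{S}(k).\]
\end{theorem}

\begin{proof}
Choose a tower $\Q=k_0\subset\dots\subset k_m=k$ of cyclic extensions of prime degree. By \cite{AC}, each block $\Pi_i$ has a base change $\Pi_{i,k}$, which is an isobaric sum of unitary cuspidal representations. Proposition \ref{prop:LK} gives
\[L^S(s+r,H_\gen/k)=\prod_\psi\prod_iL^S(s,\Pi_{i,k})^{m_i}.\]
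This proves the meromorphic continuation. The order of the pole of $L^S(s,\Pi_{i,k})$ at $s=1$ is the multiplicity of the trivial character in $\Pi_{i,k}$.

At each step of the tower, the base change of a cuspidal representation $\Sigma$ is either cuspidal or the sum of the Galois conjugates of one cuspidal representation. So if one of its summands has all its weights equal to zero at every infinite place, the same is true of $\Sigma$. Descending the tower, we see that $\Pi_{i,k}$ can contain the trivial character only if all the weights of $\Pi_i$ vanish.

For such a block, $\rho_i$ is Artin by Lemma \ref{lem:shape}(2), and the order of the pole is $\dim\rho_i^{\Gamma_k}$. Dihedral blocks contribute nothing because $k$ is admissible. The quadratic characters contribute $\sum_\psi d_\psi(k)$, and Theorem \ref{thm:main} identifies this number with the dimension of $\mathcal{Z}(k)=\mathcal{S}(k)$.
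\end{proof}

Theorems \ref{intro2} and \ref{intro3} follow from Theorems \ref{thm:main} and \ref{thm:pole} by Lemma \ref{lem:CM}.

\end{document}
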